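\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Gal}{\mathcal{G}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ht}{H^{\mathrm{top}}}
\newcommand{\dlog}{d\log}
\newcommand{\ep}{\varepsilon}
\newcommand{\Spec}{\operatorname{Spec}}

\title{The Motivic Galois Group and\\ Cohomologies of Configuration Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Massless Feynman amplitudes in $D$ dimensions are regular functions on complements of light cones. The de Rham cohomologies of these complements measure the ambiguity in Nikolov's equations for anomalies. We take the cohomology algebras of all graphs together, with the maps induced by inclusions of graphs, and determine their automorphism group. For every even $D\geqslant4$ it is the motivic Galois group of all mixed motives over $\Q$, times two evident factors, the grading and the parity. Thus the Galois theory of periods can be defined in terms of Feynman graphs and rational forms alone. As a consequence, the formal period conjecture is equivalent to the statement that functoriality and multiplicativity account for all homogeneous relations among the periods of these spaces.
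\end{abstract}

\tableofcontents

\section{Introduction}\label{se1}

A perturbative computation in massless quantum field theory (QFT) has an algebraic part, in which propagators are multiplied and the products are reduced modulo total derivatives, and a transcendental part, in which the results are integrated. Nikolov \cite{N} set out to locate the border between the two in the computation of anomalies, and of the beta function in particular. He reduced the algebraic part to the de Rham cohomology of certain complex configuration spaces. He also conjectured that in even dimensions the transcendental part contributes only multiple zeta values.

In this paper we determine how much the algebraic part knows about the transcendental one. Two systems of periods that respect the algebraic structure of the cohomologies differ by an automorphism of that structure, so the problem is to find the group of automorphisms. We show that, apart from two evident factors, it is the motivic Galois group of $\Q$. In other words, the cohomologies of configuration spaces constrain their periods exactly as much as the whole of algebraic geometry does.

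\subsection{Motivation from perturbative QFT}\label{se1.1}

In position space, the unrenormalized massless amplitudes with $n+1$ points form the algebra
\begin{equation}\label{On}
\mathcal{O}_{n+1}=\Q[x_1,\dots,x_n]\bigl[\,1/(x_v-x_w)^2 : 0\leqslant v<w\leqslant n\,\bigr],
\end{equation}
where $x_v$ has $D$ components and $x_0=0$. By \cite[Sect.~3]{N}, the failure of renormalization to commute with derivatives satisfies recursive cohomological equations. These determine it, up to a change of renormalization, only modulo the dual of the de Rham cohomology group $H^{Dn-1}(\mathcal{O}_{n+1})$. This is where transcendental numbers enter.

The groups $H^i(\mathcal{O}_{n+1})$ are not independent of each other. Classes can be multiplied, and every Feynman graph $G$ gives a subalgebra of (\ref{On}) with its own cohomology $H^*(G)$. Allowing the point at infinity to be a vertex, we obtain a functor $G\mapsto H^*(G)$ from graphs to graded algebras. Its definition involves no masses, no momenta and no contours. Our main result, Theorem~\ref{main}, is the isomorphism
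\[
\mathrm{Aut}\bigl(G\mapsto H^*(G)\bigr)\;\cong\;\Gal\times\Gm\times\mu_2
\qquad(D\geqslant4\text{ even})
\]
for the automorphisms that commute with parity. Here $\Gal$ is the Galois group of Nori's category of mixed motives over $\Q$, the group $\Gm$ acts by the degree, and $\mu_2$ acts by parity.

Earlier work shows that motivic Galois groups act on Feynman integrals, and that the motives involved are complicated. Belkale and Brosnan \cite{BB} used Mn\"ev's universality theorem to prove that graph hypersurfaces generate a localization of the Grothendieck ring of varieties. Brown and Schnetz \cite{BS}, and Brown and Doryn \cite{BD}, found non-Tate motives in $\phi^4$ theory. Brown \cite{Br2} defined the cosmic Galois group as a quotient of a motivic Galois group. We prove a converse of a different kind: every symmetry of the cohomologies is motivic.

The model for such a converse is the theory of configurations in the plane. There the symmetries form the Grothendieck--Teichm\"uller group \cite{Dr,Fre}. By Brown's theorem \cite{Br1} and the recent proofs of the Deligne--Drinfeld conjecture \cite{OAI,Hi}, this is the Galois group of mixed Tate motives over $\Z$. In the plane one needs homotopical data to see it. For $D\geqslant4$ the cohomology algebras suffice, and they give all motives. Presentations of Galois groups by the fundamental groups of classes of varieties are due to Pop \cite{Po} in the profinite case and to Ayoub \cite{A3} in the motivic case.

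Sect.~\ref{se2} contains the definitions and the main theorem. In Sect.~\ref{se3} we realize algebraic varieties, and the morphisms between them, by cuts of graphs. The constructions descend from those of von Staudt and Mn\"ev, as in \cite{BB}; for the related geometry of incident lines see \cite{HMPS}. Unlike the usual ones, they must be transversal and nowhere degenerate, since otherwise cohomology would be lost. In Sect.~\ref{se4} we identify the resulting action with a motivic one. The main outside input is Ayoub's presentation of periods by integrals over cubes. We pass from cubes to closed cycles by means of the classical conic bundles $xy=\varphi(z)$.

\medskip
\noindent\textit{Some common notations.}
Varieties are reduced schemes of finite type over $\Q$ and need not be connected. We write $H^*$ for algebraic de Rham cohomology. If $Z$ is smooth and affine of pure dimension $d$, then $\Ht(Z):=H^d(Z)$, and the higher cohomology vanishes. The letter $R$ denotes a commutative algebra of coefficients, and we usually omit $\otimes R$. The integral of a class $\omega$ over a cycle $\gamma$ is $\langle\gamma,\omega\rangle$.

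\section{Cohomologies of configuration spaces of graphs}\label{se2}

\subsection{Preliminary notions}\label{se2.1}

Fix $D=2m-2$ with $m\geqslant3$. On $V=\Q^D\oplus\Q^2$ we take the bilinear form
\[
\bigl\langle(x,a,b),(x',a',b')\bigr\rangle=ab'+a'b-2\,x\cdot x'.
\]
The quadric $\mathcal{Q}\subset\mathbb{P}(V)$ of null lines is the conformal compactification of Euclidean space. A point $x$ corresponds to $X(x)=(x,1,x^2)$, and $\langle X(x),X(y)\rangle=(x-y)^2$. We put $X_0=(0,1,0)$ and $X_\infty=(0,0,1)$.

\begin{Definition}
A \textbf{graph} is a finite connected simple graph $G$ with a marked edge, whose ends are called $0$ and $\infty$. A morphism of graphs is an injection of vertex sets that fixes $0$ and $\infty$ and sends edges to edges. If $G$ has $n$ further vertices, its \textbf{configuration space} is
\[
U_G=\bigl\{(X_v)\in\mathcal{Q}^n:\ \langle X_v,X_w\rangle\neq0\text{ for every edge }vw\bigr\},
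\]
with $X_0$ and $X_\infty$ fixed as above. We write $H^*(G):=H^*(U_G)$.
\end{Definition}

Choose a spanning tree $T$ containing the marked edge. Normalize each vector $X_v$, $v\neq0,\infty$, by requiring that its product with the vector of its parent be $1$. The variety $U_T$ is an iterated bundle of affine spaces, hence smooth and affine of dimension $Dn$. Every edge $e=vw$ of $G$ gives a regular function $g_e=\langle X_v,X_w\rangle$ on $U_T$, and $U_G$ is the open set where all $g_e$ are invertible. If $\infty$ is joined to every vertex, $\mathcal{O}(U_G)$ is the subalgebra of (\ref{On}) in which only the propagators of $G$ are inverted. The complete graph gives (\ref{On}) itself.

A morphism $G\to G'$ induces $U_{G'}\to U_G$ and hence a map of graded algebras $H^*(G)\to H^*(G')$. If $G_1\vee G_2$ is obtained by gluing two graphs along their marked edges, then $U_{G_1\vee G_2}=U_{G_1}\times U_{G_2}$. Finally, let $\rho$ be the reflection of $\Q^D$ in a coordinate hyperplane. It acts on every $U_G$ and splits $H^*(G)$ into an \textit{even} and an \textit{odd} part. These words will always refer to $\rho$ and never to the degree.

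\subsection{The automorphism group}\label{se2.2}

\begin{Definition}
For a $\Q$--algebra $R$, let $\Gamma(R)$ be the group of families $\alpha=(\alpha_G)$ of automorphisms of the graded $R$--algebras $H^*(G)\otimes R$ that commute with $\rho$ and with all morphisms of graphs.
\end{Definition}

This defines an affine group scheme $\Gamma$ over $\Q$. It receives three commuting homomorphisms. An element $\theta\in\Gm$ acts on $H^i(G)$ by $\theta^i$. An element $\delta\in\mu_2$ acts by $1$ on even classes and by $\delta$ on odd ones. The group $\Gal$ of tensor automorphisms of the de Rham realization of Nori motives over $\Q$ (see \cite{HM}) acts on the cohomology of all varieties, compatibly with pullbacks and cup products.

\begin{Theorem}\label{main}
For every even $D\geqslant4$ the homomorphism
\[
\Gal\times\Gm\times\mu_2\longrightarrow\Gamma
\]
is an isomorphism of affine group schemes over $\Q$.
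\end{Theorem}

It is enough to check this after base change to $\C$, so $R$ will be a $\C$--algebra in the proof. We begin by removing the factor $\Gm$.

\begin{Lemma}\label{H1}
Every $\alpha\in\Gamma(R)$ acts on all the spaces $H^1(G)$ by one and the same scalar.
\end{Lemma}

\begin{proof}
By the Gysin sequence, $H^1(G)$ consists of the combinations of the forms $\dlog\langle X_v,X_w\rangle$, taken over the unmarked edges, that have total degree zero in each variable vector. It therefore embeds in $H^1$ of the complete graph on the same vertices. The latter has the basis $\dlog u_{vw}$, where $u_{vw}=(x_v-x_w)^2$.

Consider the three graphs formed by the marked edge and one of the triangles $\{0,\infty,v\}$, $\{\infty,v,w\}$, $\{0,v,w\}$. Their first cohomologies are the lines spanned by
\[
\dlog u_{0v},\qquad \dlog u_{vw},\qquad \dlog u_{vw}-\dlog u_{0v}-\dlog u_{0w}.
\]
So these classes are eigenvectors of $\alpha$, with eigenvalues independent of $v$ and $w$. The last expression forces the three eigenvalues to agree.
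\end{proof}

Thus $\Gamma=\Gamma_1\times\Gm$, where $\Gamma_1$ is the subgroup acting trivially on all $H^1(G)$. Let $\chi$ be the character of $\Gal$ on $\Q(1)$, so that $g\in\Gal$ multiplies logarithmic derivatives by $\chi(g)^{-1}$. Define
\[
\tilde g:=\chi(g)^i\,g\quad\text{on cohomology of degree }i .
\]
Then $\tilde g\in\Gamma_1$, and we have to prove that $(g,\delta)\mapsto\tilde g\,\delta$ is an isomorphism $\Gal\times\mu_2\to\Gamma_1$.

\subsection{Cuts}\label{se2.3}

Let $C$ be a set of unmarked edges of $G$ such that $G\setminus C$ is connected. We call the edges in $C$ \textit{cut} and the others \textit{ordinary}, and define the functions $g_e$ by a spanning tree of $G\setminus C$. The pair $(G,C)$ is a \textbf{diagram} if the differentials $dg_e$, $e\in C$, are linearly independent at every point of
\[
Y=\{g_e=0:\ e\in C\}\subset U_{G\setminus C}.
\]
The smooth affine variety $Y$ is the \textbf{locus} of the diagram. A \textit{subdiagram} of $(G',C')$ is a diagram $(G,C)$ such that $G\subset G'$ and $C$ consists of the edges of $C'$ that lie in $G$.

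\begin{Lemma}\label{cut}
The iterated residue $\Ht(U_G)\to\Ht(Y)$ is surjective. Its kernel is the sum of the images of $\Ht(U_{G\setminus e})$, $e\in C$.
\end{Lemma}

\begin{proof}
On the affine variety $W=U_{G\setminus C}$ there is an exact sequence of differential modules
\[
\bigoplus_{e\in C}\mathcal{O}_W\Bigl[\,1\Big/\prod_{e'\in C\setminus e}g_{e'}\Bigr]\longrightarrow\mathcal{O}_W\Bigl[\,1\Big/\prod_{e\in C}g_e\Bigr]\longrightarrow\mathcal{H}^{|C|}_Y(\mathcal{O}_W)\longrightarrow0 .
\]
Since $Y$ is smooth of codimension $|C|$, the last term is the direct image of $\mathcal{O}_Y$ as a differential module. Top de Rham cohomology on $W$ is a cokernel, so it is right exact. Applying it gives the assertion.
\end{proof}

The kernel is described by morphisms of graphs. Hence $\Gamma$ acts on $\Ht(Y)$, commuting with $\rho$. The residue is a morphism of motives with a Tate twist by $-|C|$, so $\tilde g$ acts on $\Ht(Y)$ as $\chi(g)^{\dim Y}g$. If two diagrams are glued along their marked edges, their loci multiply, and $\Gamma$ acts on $\Ht(Y_1)\otimes\Ht(Y_2)$ diagonally.

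\begin{Lemma}\label{sub}
Let $(G,C)$ be a subdiagram of $(G',C')$, let $p:Y'\to Y$ be the projection of the loci, and suppose that $i=\dim Y'-\dim Y\geqslant0$. Then the map
\[
H^i(G'\setminus C')\otimes\Ht(Y)\longrightarrow\Ht(Y'),\qquad x\otimes\omega\longmapsto x|_{Y'}\wedge p^*\omega,
\]
is $\Gamma_1$--equivariant. In particular, $p^*$ is equivariant when $\dim Y'=\dim Y$.
\end{Lemma}

\begin{proof}
Consider the map
\[
H^i(G'\setminus C')\otimes\Ht(U_G)\longrightarrow\Ht(U_{G'}),\qquad x\otimes\xi\longmapsto x\wedge\xi\wedge\bigwedge_{e\in C'\setminus C}\dlog g_e .
\]
It is equivariant, because $\Gamma_1$ fixes the logarithmic factors. If $\xi$ comes from $G\setminus e$ with $e\in C$, the image comes from $G'\setminus e$. So the map descends to the quotients of Lemma~\ref{cut}. To compute it there, extend a top form $\omega$ on $Y$ to a regular form $\hat\omega$ on $U_{G\setminus C}$ and take $\xi=\hat\omega\wedge\bigwedge_{e\in C}\dlog g_e$. The image has simple poles along the cut edges. Its residue is $x|_{Y'}\wedge p^*\omega$, up to a fixed sign.
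\end{proof}

\section{Algebraic varieties as cuts of graphs}\label{se3}

\subsection{Frames}\label{se3.1}

Let $V_s=\Q^{2m}$ have the basis $\ep_p$, $p=\pm1,\dots,\pm m$, with $\langle\ep_p,\ep_{-p}\rangle=1$ and all other products zero. We write $X=\sum X_p\ep_p$, so that $X_p=\langle X,\ep_{-p}\rangle$.

A \textbf{frame} is a similitude $\phi:V_s\to V$ that sends $\ep_1$ to $X_0$ and $\ep_{-1}$ to a multiple of $X_\infty$. Frames form a variety $\Fr$ over $\Q$, which need not have rational points. It is a torsor under the group $K\cong GO(D)$ of similitudes of $V_s$ that fix $\ep_1$ and the line through $\ep_{-1}$. Over $\C$ it has two components, which $\rho$ interchanges. Each is isomorphic to a connected reductive group, whose top cohomology has dimension one. Therefore
\begin{equation}\label{Apm}
\Ht(\Fr)=A^+\oplus A^-,
\end{equation}
where the even part $A^+$ and the odd part $A^-$ are lines. A nonzero element of either line is nonzero on both components.

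The variety $\Fr$ is the locus of the following diagram $F_0$. Take vertices $v_p$, with $v_1=0$ and $v_{-1}=\infty$. Join $v_p$ to $v_{-p}$ by an ordinary edge and to all other $v_q$ by cut edges. For $r=2,\dots,m$ and for $r=-2$ add a vertex $w_r$. Join it by ordinary edges to $v_{-1}$ and $v_{-r}$, and by cut edges to the $D-1$ vertices $v_{-q}$ with $q\neq\pm1,r$. The ordinary edges form a connected graph.

On the locus, the $v_p$ are the lines of a basis of $V$. The map sending a system of vectors to its Gram matrix is a submersion at a basis, so the cut edges among the $v_p$ are transversal. The cut edges at $w_r$ set $D-1$ of its affine coordinates to zero. Thus $F_0$ is a diagram. At a point of its locus there is a unique frame $\phi$ with
\[
v_p=\phi(\ep_p),\qquad w_r=\phi(\ep_1+\ep_r)
\]
as points of $\mathcal{Q}$. Indeed, the points $w_r$ normalize the vectors $\phi(\ep_r)$. This fixes the multiplier $\langle\phi(\ep_2),\phi(\ep_{-2})\rangle$, which normalizes the remaining vectors.

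Suppose that a diagram contains $F_0$ as a subdiagram and has no further edges between the vertices of $F_0$. Applying $\phi^{-1}$ to all vertices identifies its locus with $\Fr\times Z$. Here $Z$ is the space of configurations in the quadric of $V_s$ that satisfy the same conditions, with the vertices of $F_0$ held at the points $\ep_p$ and $\ep_1+\ep_r$. The reflection $\rho$ acts on the factor $\Fr$ only. We say that the diagram \textbf{presents} $Z$, and from now on we describe vertices by their positions in $V_s$.

\subsection{Arithmetic with light cones}\label{se3.2}

To add a vertex $X$ \textit{in the chart $p$} means to join it by an ordinary edge to the vertex at $\ep_{-p}$. We can then put $X_p=1$, and the $D$ numbers $X_r$, $r\neq\pm p$, are free affine coordinates. A cut edge to the vertex at $\ep_{-r}$ imposes $X_r=0$.

We say that a function $c\in\mathcal{O}(Z)$ is \textbf{stored at} $(r,p)$, where $r\neq\pm p$, if the diagram has a vertex at
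\[
\ep_{-r}-c\,\ep_{-p}.
\]
A cut edge from $X$ to this vertex imposes $X_r=cX_p$.

If $D$ cut edges determine the coordinates of a new vertex by a triangular linear system with diagonal entries $\pm1$, the enlarged graph is again a diagram and presents the same $Z$. A sequence of such steps is an \textbf{inessential extension}. We shall use the following ones. Coordinates of a new vertex that are not mentioned are cut to zero.

\begin{itemize}
\item[(e1)] \textit{Reading.} If a vertex $X$ has $X_p=1$ on $Z$, then $X_r$ can be stored at $(r,p)$. Add $X'=\ep_{-r}+t\,\ep_{-p}$ in the chart $-r$ and cut the edge $XX'$. Its equation is $t+X_r=0$.

\item[(e2)] If $c$ is stored at $(r,p)$, then $-c$ can be stored at $(-p,-r)$. This is (e1) applied to the vertex that stores $c$.

\item[(e3)] If $c$ is stored at $(r,p)$, a sign $\sigma=\pm1$ is stored at $(r',r)$, and $r'\neq\pm p$, then $\sigma c$ can be stored at $(r',p)$. Add a vertex in the chart $p$ with $X_r=c$ and $X_{r'}=\sigma X_r$, and read $X_{r'}$.
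\end{itemize}

\begin{Lemma}\label{kit}
There is an inessential extension $F$ of $F_0$ that has a vertex at every point of the set
\[
E=\{\ep_p\}\cup\{\ep_p\pm\ep_r:\ r\neq\pm p\}.
\]
In a diagram containing $F$, after suitable inessential extensions, every integer polynomial in stored functions can be stored at any place. Moreover, a vertex can be added in any chart with such polynomials as its coordinates.
\end{Lemma}

\begin{proof}
A sign stored at $(r,p)$ is also stored at $(p,r)$. For $r=2,\dots,m,-2$ the vertex $w_r$ stores $-1$ at $(-1,-r)$, so (e2) stores $+1$ at $(1,r)$. For $j\geqslant3$, step (e3) gives a sign at $(-2,j)$, step (e2) gives one at $(2,-j)$, and (e3) gives one at $(1,-j)$. Now there is a sign at every place $(1,r)$. By (e2) and (e3) there is one at every place.

Both signs can be stored at $(-2,-3)$. On one hand, $+1$ at $(1,2)$ and $(1,3)$ gives $+1$ at $(2,3)$ by (e3), and then $-1$ at $(-2,-3)$ by (e2). On the other hand, $-1$ at $(-1,-2)$ and $(-1,-3)$ gives $+1$ at $(-2,-3)$. Since $m\geqslant3$, the moves $(r,p)\mapsto(r',p)$ with $r'\neq\pm r,\pm p$, together with $(r,p)\mapsto(-p,-r)$, connect all places. So both signs can be stored everywhere, and this defines $F$. The same moves now transport any stored function, with either sign, to any place. In particular, stored functions can be prescribed as the coordinates of a new vertex.

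Finally, let $x,y,z$ be stored. Add the vertex $X=\ep_1+x\ep_2+y\ep_3$. Then add $X'=\ep_{-2}+z\ep_{-3}+t\ep_{-1}$ in the chart $-2$, with $t$ determined by the cut edge $XX'$. Its equation is
\[
t+x+yz=0.
\]
Reading $t$ and changing the sign stores $x+yz$. With the constants $0,\pm1$ this operation gives all integer polynomials.
\end{proof}

From now on a presentation is a diagram that contains $F$ as a subdiagram, with no further edges between the vertices of $F$. Three other operations change the presented variety. A new vertex with only $D-1$ coordinates cut to zero presents $Z\times\A^1$, and its remaining coordinate can be stored. If $c$ is stored at $(r,p)$ by a newly added vertex, the edge from that vertex to $\ep_p$ has the function $-c$. Adding it as an ordinary edge presents $\{c\neq0\}$. Adding such edges as cut edges presents $\{c_1=\dots=c_k=0\}$, provided these equations are transversal.

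We also need access to the vertices of an arbitrary presentation, which need not lie in any fixed chart.

\begin{Lemma}\label{read}
Let a diagram present $Z$. Then $Z$ is a transversal complete intersection in a principal open subset of an affine space whose coordinates can be stored after an inessential extension. Consequently, every regular function on $Z$ can be stored after multiplication by a unit.
\end{Lemma}

\begin{proof}
Call a \textit{kit} a morphism $h:Z\to O(V_s)$ together with vertices at all the points $h(s)$, $s\in E$. The diagram $F$ is a kit with $h=1$. Everything above holds relative to any kit, using coordinates in the basis $h(\ep_p)$.

Choose a spanning forest of ordinary edges rooted at the vertices $v_p$. Every other vertex of $F$ is joined to some $v_p$ by an ordinary edge, and we attach it by such an edge. We shall construct, going away from the roots, a kit for each vertex in which that vertex is a basis vector.

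Suppose that the parent of a vertex $y$ is the basis vector $h(\ep_{-p})$ of a kit. Then $y$ lies in the chart $p$ of that kit, and its coordinates $b=(b_r)_{r\neq\pm p}$ can be read. Let $\tau_b\in O(V_s)$ be the corresponding translation:
\begin{gather*}
\tau_b(\ep_{-p})=\ep_{-p},\qquad \tau_b(\ep_{-r})=\ep_{-r}-b_r\,\ep_{-p},\\
\tau_b(\ep_p)=\ep_p+\sum_{r\neq\pm p}b_r\ep_r-\frac12\sum_{r\neq\pm p}b_rb_{-r}\,\ep_{-p}.
\end{gather*}
Then $y=h\tau_b(\ep_p)$. For each $s\in E$, the coordinates of $\tau_b(s)$ are integer polynomials in $b$, and one of them is identically $\pm1$. By Lemma~\ref{kit} we can add vertices at the points $h\tau_b(s)$. This gives a kit $h\tau_b$ with $y$ as a basis vector.

A function $c$ stored at $(r,p)$ in the new kit is the function $c+b_r$ stored at $(r,p)$ in the old one. Hence anything stored in the new kit can be stored in the old one. By induction, the coordinates $b$ of all vertices can be stored in the kit $F$.

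For the vertices of $F$ these coordinates are constants. For the others they identify the configurations allowed by the forest with an affine space. The remaining ordinary edges define a principal open subset, and the cut edges define $Z$ in it transversally. The last assertion follows by clearing denominators.
\end{proof}

\subsection{The action on the cohomology of varieties}\label{se3.3}

Let $\mathcal{V}$ be the class of smooth affine varieties of pure dimension whose cotangent bundle is stably free. By Lemma~\ref{read}, every presented variety belongs to $\mathcal{V}$.

\begin{Lemma}\label{closed}
Let $Z'\subset Z$ be a smooth closed subvariety with free conormal bundle. Every presentation of $Z$ is a subdiagram of a presentation of $Z'$. Every variety in $\mathcal{V}$ has a presentation.
\end{Lemma}

\begin{proof}
Let $I$ be the ideal of $Z'$, and lift a basis of $I/I^2$ to $c_1,\dots,c_k\in I$. By Nakayama's lemma there is a function $c\equiv1\bmod I$ such that $I$ is generated by the $c_j$ after $c$ is inverted. Thus
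\[
Z'=\{c\neq0,\ c_1=\dots=c_k=0\}
\]
transversally. By Lemma~\ref{read} we may assume that all these functions are stored. This gives the first assertion.

If $Z'\in\mathcal{V}$, its conormal bundle in an affine space is stably free. It becomes free when enough coordinates are added. Since affine spaces have presentations, the second assertion follows from the first.
\end{proof}

Let $\alpha\in\Gamma_1(R)$. Through the diagram $F$ it acts on the lines $A^\pm$ of (\ref{Apm}) by invertible scalars $a^\pm(\alpha)$. Given a presentation of $Z$, it acts on the even part $A^+\otimes\Ht(Z)$ of $\Ht(\Fr\times Z)$. We write this action as
\begin{equation}\label{defaZ}
a^+(\alpha)\otimes\alpha_Z .
\end{equation}
The map $\alpha\mapsto\alpha_Z$ is a homomorphism. For $\alpha=\tilde g$ we have $\alpha_Z=\chi(g)^{\dim Z}g$, and for $\alpha\in\mu_2$ we have $\alpha_Z=1$.

\begin{Proposition}\label{functor}
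For $Z\in\mathcal{V}$ the automorphism $\alpha_Z$ does not depend on the presentation. Moreover:
\begin{itemize}
\item[\rm(a)] $\alpha_{Z_1}\circ f^*=f^*\circ\alpha_{Z_2}$ for every morphism $f:Z_1\to Z_2$ between varieties in $\mathcal{V}$ of the same dimension;
\item[\rm(b)] $\alpha_{Z_1\times Z_2}=\alpha_{Z_1}\otimes\alpha_{Z_2}$;
\item[\rm(c)] $\alpha_Z=1$ for $Z=\Spec\Q$ and for $Z=\Gm$.
\end{itemize}
\end{Proposition}

\begin{proof}
Extend a presentation of $Z$ to one of $Z\times\Gm$ by adding a free coordinate $z$ and inverting it. The new ordinary edge gives a class in $H^1$ that restricts to $\dlog z$, modulo a class from $\Fr\times Z$. By Lemma~\ref{sub} the isomorphism
\begin{equation}\label{stab}
\Ht(Z)\longrightarrow\Ht(Z\times\Gm),\qquad\omega\longmapsto\dlog z\wedge\omega,
\end{equation}
is equivariant. Since $\alpha_{\Spec\Q}=1$ for the presentation $F$, this proves (c) for these particular presentations.

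We now prove (a) for arbitrary presentations of $Z_1$ and $Z_2$. The case $f=\mathrm{id}$ then gives the independence of the presentation. By (\ref{stab}) we may multiply both varieties by a torus, and so assume that the cotangent bundle of $Z_2$ is free. Gluing the two presentations along $F$ presents $Z_1\times Z_2$. The conormal bundle of the graph $Z'\subset Z_1\times Z_2$ of $f$ is $f^*\Omega^1_{Z_2}$, which is free. By Lemma~\ref{closed} there is a presentation of $Z'$ containing both given presentations as subdiagrams. All three varieties have the same dimension. By Lemma~\ref{sub}, the pullbacks along the projections $p_j:Z'\to Z_j$ are equivariant. Since $p_1$ is an isomorphism, $f^*=(p_1^*)^{-1}p_2^*$ is equivariant as well.

For (b), glue presentations of $Z_1$ and $Z_2$ along the marked edge only. The locus is $\Fr\times Z_1\times\Fr\times Z_2$, with two frames $\phi_1$ and $\phi_2$. Regard this diagram as a presentation by means of the first copy of $F$. It then presents $Z_1\times K\times Z_2$, the coordinate on $K$ being $\phi_1^{-1}\phi_2$. The line $A^+\otimes A^+$ in $\Ht(\Fr\times\Fr)$ is even, so it has the form $A^+\otimes\Q\kappa$ with $0\neq\kappa\in\Ht(K)$. As $\alpha$ acts diagonally on the product of the two loci, we get
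\[
\alpha_{Z_1\times K\times Z_2}(\omega_1\otimes\kappa\otimes\omega_2)
=a^+(\alpha)\;\alpha_{Z_1}\omega_1\otimes\kappa\otimes\alpha_{Z_2}\omega_2 .
\]
Apply the same formula to the pair $(Z_1\times Z_2,\Spec\Q)$. The two results agree by (a), applied to the isomorphism that permutes the factors. This is (b).
\end{proof}

\section{Identification with the motivic Galois group}\label{se4}

\subsection{Formal periods}\label{se4.1}

We recall two known results. Let $P$ be the algebra of formal periods. It is generated by the symbols $[X,Y,\omega,\gamma]$ of pairs of varieties over $\Q$, subject to bilinearity, functoriality and the boundary relation, with the symbol of $2\pi i$ inverted. By Nori's theorem \cite{HM}, $\Spec P$ is the torsor of tensor isomorphisms between the de Rham and Betti realizations. Integration is a complex point of it. So for a $\C$--algebra $R$, every homomorphism $P\to R$ has the form
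\begin{equation}\label{nori}
[X,Y,\omega,\gamma]\longmapsto\langle\gamma,g\,\omega\rangle
\end{equation}
for a unique $g\in\Gal(R)$.

Let $\mathcal{A}_n$ be the algebra of functions that are holomorphic near the closed unit polydisc in $\C^n$ and algebraic over $\Q(z_1,\dots,z_n)$. It is the filtered colimit of the algebras $\mathcal{O}(N)$, where $N$ is an affine \'etale scheme over $\A^n_\Q$ equipped with a holomorphic section near the polydisc. Let $\partial N$ be the divisor $\prod z_j(1-z_j)=0$ in $N$. Denote by $P^+$ the quotient of $\bigcup_n\mathcal{A}_n$ by the span of the Stokes elements
\begin{equation}\label{stokes}
\partial_{z_j}f-f|_{z_j=1}+f|_{z_j=0}.
\end{equation}
It is an algebra under the product $f(z_1,\dots,z_n)\,f'(z_{n+1},\dots,z_{n+n'})$. Let $p_0\in P^+$ be the class of $2\pi i$, obtained by cutting the integral $\oint dz/z$ into short arcs.

\begin{Theorem}[{Ayoub \cite[Sect.~2.2]{A2}, based on \cite{A1} and \cite{CG}}]\label{ayoub}
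The assignment
\[
f\longmapsto\bigl[N,\partial N,f\,dz_1\wedge\dots\wedge dz_n,[0,1]^n\bigr]
\]
induces an isomorphism $P^+[p_0^{-1}]\cong P$.
\end{Theorem}

Fix $\alpha\in\Gamma_1(R)$. We shall construct a homomorphism $P^+\to R$ from the automorphisms $\alpha_Z$, and then show that it determines them.

\subsection{Integrals over cubes}\label{se4.2}

The automorphisms $\alpha_Z$ act on absolute cohomology, so we replace the interval by a sphere. Let $B$ be the smooth affine surface
\[
xy=z(1-z).
\]
The form $\varpi=dz\wedge dx/x$ is regular on $B$ and spans $H^2(B)$. Hence $\alpha_B\varpi=\nu\varpi$ for some $\nu=\nu(\alpha)\in R^\times$. Orient the sphere
\[
\Sigma=\{0\leqslant z\leqslant1,\ |x|=|y|\}\subset B(\C)
\]
so that $\langle\Sigma,\varpi\rangle=2\pi i$. We shall use the fact that the conics $xy=c$ deformation retract onto their subsets $|x|=|y|$, continuously in $c$.

For $N\to\A^n$ as above, put $B_N=N\times_{\A^n}B^n$. It is \'etale over $B^n$, so it belongs to $\mathcal{V}$, and it contains the cycle $\Sigma^n$. Write $\varpi^n$ for the product of the forms $\varpi$ on the $n$ factors. For $f\in\mathcal{O}(N)$ define
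\begin{equation}\label{lambda}
\lambda_\alpha(f)=(2\pi i\,\nu)^{-n}\,\bigl\langle\Sigma^n,\ \alpha_{B_N}[f\varpi^n]\bigr\rangle\in R .
\end{equation}

\begin{Lemma}\label{hom}
Formula (\ref{lambda}) defines an algebra homomorphism $\lambda_\alpha:P^+\to R$. For $g\in\Gal(R)$, the homomorphism $\lambda_{\tilde g}$ is the one given by (\ref{nori}).
\end{Lemma}

\begin{proof}
By Proposition~\ref{functor}(a), the value (\ref{lambda}) does not depend on $N$. By (b) and the definition of $\nu$, it is multiplicative and does not change when a variable is added on which $f$ does not depend. By (c), $\lambda_\alpha(1)=1$.

It remains to show that $\lambda_\alpha$ kills (\ref{stokes}), say for $j=1$. Write
\[
f=(1-z_1)\,f|_{z_1=0}+z_1\,f|_{z_1=1}+z_1(1-z_1)\,h,\qquad h\in\mathcal{A}_n,
\]
and choose $N$ with $h\in\mathcal{O}(N)$. The element (\ref{stokes}) equals $\partial_{z_1}\bigl(z_1(1-z_1)h\bigr)$. On $B_N$ we have
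\[
\partial_{z_1}\bigl(z_1(1-z_1)h\bigr)\,\varpi^n=d\bigl(h\,y_1\,dx_1\wedge\varpi_2\wedge\dots\wedge\varpi_n\bigr).
\]
So the class in (\ref{lambda}) is zero.

For the second assertion consider the morphism
\[
N\times\Gm^n\longrightarrow B_N,\qquad x_j=z_j\tau_j,\quad y_j=(1-z_j)/\tau_j .
\]
It maps $\partial N\times\Gm^n$ into the preimage $\partial B_N$ of $\partial N$, and it pulls $\varpi_j$ back to $dz_j\wedge\dlog\tau_j$. By the retraction above, it sends the product of $[0,1]^n$ and the unit torus to the class of $\Sigma^n$ in $H_{2n}(B_N,\partial B_N)$. Functoriality of the action of $g$ gives
\[
\langle\Sigma^n,g[f\varpi^n]\rangle=\bigl(2\pi i/\chi(g)\bigr)^n\,\bigl\langle[0,1]^n,\ g[f\,dz_1\wedge\dots\wedge dz_n]\bigr\rangle .
\]
Since $\tilde g=\chi(g)^{2n}g$ in degree $2n$ and $\nu(\tilde g)=\chi(g)$, the powers of $\chi(g)$ in (\ref{lambda}) cancel.
\end{proof}

\subsection{Integrals over closed cycles}\label{se4.3}

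\begin{Lemma}\label{grid}
Let $W$ be a principal open subset of $\A^n$, let $\omega$ be a regular $n$--form on $W$, and let $\gamma\in H_n(W(\C),\Z)$. There is $p\in P^+$, obtained by cutting $\int_\gamma\omega$ into integrals over cubes, such that
\[
\langle\gamma,\alpha_W\,\omega\rangle=\nu(\alpha)^n\,\lambda_\alpha(p)\qquad\text{for all }\alpha\in\Gamma_1(R).
\]
\end{Lemma}

\begin{proof}
Decompose $\C^n=\mathbb{R}^{2n}$ into the cells of the lattice $\eta\,\Z[i]^n$, with $\eta>0$ rational. For small $\eta$ we can represent $\gamma$ by a cellular cycle such that the closed polydisc of radius $\eta$ around each of its vertices lies in $W(\C)$. Choose $\varphi\in\Q[z]$ with simple roots, all lying in $\eta\,\Z[i]$, that vanishes at every coordinate of every such vertex. Let $Y\subset W$ be the divisor $\prod_j\varphi(z_j)=0$.

A cell is a product of $n$ factors, each of them a point, a segment or a square in $\C$. An $n$--dimensional cell that is not a product of segments has a point among its factors. If it occurs in $\gamma$, it therefore lies in $Y$. So modulo chains in $Y$ we have $\gamma=\sum_c k_c\,c$, where $k_c\in\Z$ and each $c$ is a product of segments $[a_j,a_j']$.

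Consider the variety and the regular form
\[
Z=\{(z,x,y):\ z\in W,\ x_jy_j=\varphi(z_j)\}\in\mathcal{V},\qquad
\Omega=\omega\wedge\bigwedge_j\dlog x_j .
\]
We compute one period of $\alpha_Z\Omega$ in two ways.

First, the subset $\prod x_j\neq0$ of $Z$ is $W\times\Gm^n$. Let $\hat\gamma\in H_{2n}(Z(\C))$ be the image of the product of $\gamma$ and the unit torus. All three parts of Proposition~\ref{functor} give
\begin{equation}\label{way1}
\langle\hat\gamma,\alpha_Z\Omega\rangle=(2\pi i)^n\,\langle\gamma,\alpha_W\omega\rangle .
\end{equation}

Second, for a cell $c$ substitute $z_j=a_j+(a_j'-a_j)\zeta_j$. Let $N_c$ be the preimage of $W$ in the affine space over $\Q(i)$ with coordinates $\zeta$. It is \'etale over $\A^n_\Q$ and has the evident section near the unit polydisc. Let $f_c\,d\zeta_1\wedge\dots\wedge d\zeta_n$ be the pullback of $\omega$. Since $\varphi$ vanishes at $a_j$ and $a'_j$, we can write $\varphi(z_j)=\zeta_j(1-\zeta_j)h_j(\zeta_j)$ with a polynomial $h_j$. We obtain a morphism
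\[
\iota_c:B_{N_c}\longrightarrow Z,\qquad(\zeta_j,x_j,y_j)\longmapsto(z_j,x_j,h_jy_j).
\]
It pulls $\Omega$ back to $f_c\varpi^n$, up to the sign of reordering the differentials. We reorder the factors of $\Sigma^n$ in the same way, so that this sign disappears.

We claim that
\[
\hat\gamma=\sum_ck_c\,\iota_{c*}\Sigma^n\quad\text{in }H_{2n}(Z(\C)).
\]
Let $Z_Y$ be the preimage of $Y$ in $Z$. After the fibrewise retraction, both sides are represented modulo $Z_Y$ by the chain $\{|x_j|=|y_j|\}$ lying over $\sum k_c\,c$. So they agree in $H_{2n}(Z,Z_Y)$. But $Z_Y$ is affine of dimension $2n-1$, so $H_{2n}(Z_Y)=0$. This proves the claim.

By Proposition~\ref{functor}(a) and (\ref{lambda}) we conclude that
\[
\langle\hat\gamma,\alpha_Z\Omega\rangle=(2\pi i\,\nu)^n\sum_ck_c\,\lambda_\alpha(f_c).
\]
Comparison with (\ref{way1}) proves the lemma, with $p=\sum k_cf_c$.
\end{proof}

\subsection{Proof of the main theorem}\label{se4.4}

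Let $\alpha\in\Gamma_1(R)$. We have to show that $\alpha=\tilde g\,\delta$ for a unique pair $(g,\delta)$.

Apply Lemma~\ref{grid} to $W=\Gm$ and $\omega=\dlog z$. By Proposition~\ref{functor}(c) it gives
\begin{equation}\label{nu}
\nu(\alpha)\,\lambda_\alpha(p_0)=2\pi i .
\end{equation}
So $\lambda_\alpha(p_0)$ is invertible. By Theorem~\ref{ayoub}, $\lambda_\alpha$ extends to $P$. By (\ref{nori}) and Lemma~\ref{hom} there is a unique $g\in\Gal(R)$ with $\lambda_\alpha=\lambda_{\tilde g}$. Equation (\ref{nu}) shows that $\nu(\alpha)=\nu(\tilde g)$. Put
\[
\beta=\tilde g^{-1}\alpha .
\]
Lemma~\ref{grid} now implies that
\begin{equation}\label{betaW}
\beta_W=1\quad\text{for every principal open subset $W$ of an affine space.}
\end{equation}

Let $G$ be any graph, with $n$ unmarked vertices, and let $0\leqslant i\leqslant Dn$. The diagram $G\vee F$, with no cut edges in $G$, presents a principal open subset $W$ of $\A^{Dn}$, as in the proof of Lemma~\ref{read}. Every complex frame identifies $W_\C$ with $(U_G)_\C$. Let $L$ be a general rational affine subspace of dimension $i$, and put $Z=W\cap L$. By the theorem of Zariski--Lefschetz type of Hamm and L\^e \cite{HL}, the restriction $H^i(W)\to H^i(Z)$ is injective.

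By Lemma~\ref{closed}, $G\vee F$ is a subdiagram of a presentation of $Z$. Apply Lemma~\ref{sub} to the subdiagram $F$ of this presentation. It gives an equivariant map
\[
H^i(G)\otimes\Ht(\Fr)\longrightarrow\Ht(\Fr\times Z),\qquad x\otimes a\longmapsto x|_{\Fr\times Z}\wedge a .
\]
For a fixed nonzero $a\in A^\pm$ this map is injective in $x$. Indeed, $a$ has top degree. So on each complex component of $\Fr$ the image is the product of $a$ with the restriction of $x$ to a fibre $\{\phi\}\times Z$, and this restriction is injective by the choice of $L$.

If $x$ and $a$ have the same parity, the image is even. The variety $Z$ is a principal open subset of $L$, so by (\ref{defaZ}) and (\ref{betaW}) the element $\beta$ multiplies the image by $a^+(\beta)$. Taking $a\in A^+$, we find $\beta x=x$ for every even $x$. Taking $a\in A^-$, we find $\beta x=\delta x$ for every odd $x$, where
\[
\delta=a^+(\beta)/a^-(\beta)
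\]
does not depend on $G$ or $i$. Nonzero odd classes exist, because $A^-\neq0$. If $x\in H^*(G)$ is one, then $x\otimes x$ is a nonzero even class on $G\vee G$. Hence $\delta^2=1$, and $\alpha=\tilde g\,\delta$.

For uniqueness, note that $\mu_2$ does not affect the automorphisms $\alpha_Z$. So any such decomposition has $\lambda_\alpha=\lambda_{\tilde g}$, which determines $g$. The action on a nonzero odd class then determines $\delta$. This completes the proof of Theorem~\ref{main}.\hfill$\Box$

\subsection{Concluding remarks}\label{se4.5}

The group $\Gamma$ and its subgroups $\Gm$ and $\mu_2$ are defined by rational forms and linear algebra over $\Q$. Tannaka duality therefore gives a definition of mixed motives in these terms.

\begin{Corollary}
Nori's category of mixed motives over $\Q$ is equivalent to the category of finite dimensional representations of $\Gamma/(\Gm\times\mu_2)$. A $\rho$--stable subspace of $H^i(G)$ is the de Rham realization of a submotive if and only if it is stable under $\Gamma$.
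\end{Corollary}

We return to the question raised in the introduction. Treat the periods $\langle\gamma,\omega\rangle$ of all the spaces $U_G$ as unknowns, and impose the equations that they obviously satisfy. These are bilinearity in $\gamma$ and in the class of $\omega$, compatibility with morphisms of graphs and with $\rho$, compatibility with cup products and units, and invertibility of the period matrices. The solutions form an affine $\Q$--scheme $\mathcal{X}$. Its ring of functions is graded by cohomological degree and by parity.

\begin{Corollary}\label{torsor}
There is an isomorphism $\mathcal{X}\cong\Spec P\times\Gm\times\mu_2$, under which actual integration corresponds to the period point of $\Spec P$ and the units of the other two factors. Consequently, the formal period conjecture, that integration $P\to\C$ is injective, holds if and only if every homogeneous polynomial relation over $\Q$ among the periods of the $U_G$ follows from the equations above.
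\end{Corollary}

\begin{proof}
The scheme $\mathcal{X}$ has a complex point, so it is a torsor under $\Gamma$. The evident morphism $\Spec P\times\Gm\times\mu_2\to\mathcal{X}$ is equivariant. By Theorem~\ref{main} it is a morphism of torsors under the same group, hence an isomorphism. Each homogeneous component of $\mathcal{O}(\mathcal{X})$ is then a copy of $P$, on which evaluation is the integration map.
\end{proof}

Thus the transcendental input needed to integrate these cohomology classes is precisely one point of the period torsor. No algebraic argument based on the structure of the $H^*(G)$ can reduce it further.

The hypothesis $D\geqslant4$ was used in Lemma~\ref{kit}, which needs planes contained in the quadric. It cannot be dropped. For $D=2$ every light cone splits over $\Q(i)$ into two components, the spaces $U_G$ become products of configuration spaces on the line, and their motives are mixed Tate over that field. The Euclidean signature, on the other hand, played no role: the proof applies to any nondegenerate rational quadratic form of even dimension $D\geqslant4$.

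We end with what is not proved here. Our theorem concerns closed cycles, and it contains no statement of transcendence. The residues of primitively divergent Euclidean amplitudes are periods of relative cohomology. They define elements of $P$, and so $\Gamma$ acts on them, but we do not determine the subring that they generate. In particular, we do not decide Nikolov's conjecture as a statement about real numbers, either in general or for a fixed renormalizable theory.

\end{document}
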